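\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Met}{\operatorname{Met}}
\newcommand{\Ein}{\operatorname{Ein}}
\newcommand{\Spinc}{\operatorname{Spin}^c}
\newcommand{\spn}{\operatorname{span}}

\begin{document}
\title[Smooth and Ricci-flat families of K3 surfaces]{Smooth and Ricci-flat families of K3 surfaces, and nonsmoothable abelian actions}
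\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the homology of the moduli space of Ricci-flat K3 surfaces with level $3$ structure splits off the homology of the corresponding classifying space of diffeomorphisms, and that smooth families and Ricci-flat families represent the same homology classes of the monodromy group. We also find a subgroup $\Z^3$ of the smooth mapping class group of the K3 surface, and a topological $\Z\times\Z$-action on $2\CP\#12\CPb$, such that no subgroup of finite index is realized by diffeomorphisms.
\end{abstract}
\maketitle

\section{Introduction}

This paper shows that, at the level of homology, smooth families of K3 surfaces have exactly the same monodromies as Ricci-flat families.

Let $K$ be the smooth $4$-manifold underlying a K3 surface, $L=H^2(K;\Z)$, and $\Gamma\subset\Aut(L)$ the image of $\Diff(K)$. Let $\Gamma(3)\subset\Gamma$ be the subgroup acting trivially on $L/3L$. For $G\subset\Gamma$, write $\Diff_G(K)$ for the preimage of $G$. A \emph{root} is an element $\delta\in L$ with $\delta^2=-2$. Let $\cT$ be the space of positive definite $3$-planes in $L\otimes\R$ which are orthogonal to no root. By the Torelli theorem, $\cM_G=(\cT\times EG)/G$ classifies families of Ricci-flat K3 surfaces of unit volume with monodromy in $G$. Forgetting the metrics gives a map
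$$
\iota\colon\cM_G\to B\Diff_G(K).
$$

\begin{Theorem}\label{thm:main}
Let $G$ be a subgroup of $\Gamma$ and $R$ a $G$-module. Assume that $G\subset\Gamma(3)$ or that $R$ is a $\Q$-vector space. Then the following hold in every degree.
\begin{enumerate}
\item The map $\iota_*\colon H_*(\cM_G;R)\to H_*(B\Diff_G(K);R)$ is split injective.
\item Let $\X\to B$ be a smooth family with monodromy in $G$ whose fiber is homeomorphic to $K$. Then the image of $H_*(B;R)$ in $H_*(G;R)$ is contained in the image of $H_*(\cM_G;R)$.
\end{enumerate}
In particular, $\cM_G$ and $B\Diff_G(K)$ have the same image in $H_*(G;R)$.
\end{Theorem}

The restriction in (2) is not vacuous, even for free abelian groups and rational coefficients. It leads to a failure of Nielsen realization which survives passage to subgroups of finite index.

\begin{Theorem}\label{thm:Z3}
The group $\pi_0\Diff(K)$ has a subgroup $A\cong\Z^3$, acting faithfully on $L$, with the following properties:
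\begin{enumerate}
\item Each subgroup of rank at most $2$ is the monodromy group of a Ricci-flat family over a torus.
\item For no subgroup $A'\subset A$ of finite index is there a smooth family over the torus $BA'$, with fiber homeomorphic to $K$, whose monodromy on $L$ is the action of $A'$. In particular, $A'$ does not lift to $\Diff(K)$.
\end{enumerate}
\end{Theorem}

Nakamura \cite{N} constructed a nonsmoothable $\Z\times\Z$-action with smoothable generators on the connected sum of an Enriques surface and $S^2\times S^2$. He asked for diffeomorphisms of such a manifold which commute up to isotopy but have no commuting representatives. Theorem~\ref{thm:Z3} gives three such diffeomorphisms of $K$, with smooth isotopies. With topological isotopies, we obtain two on a simply connected manifold, and the conclusion holds for all their powers.

\begin{Theorem}\label{thm:Z2}
The manifold $Y=2\CP\#12\CPb$ has commuting self-homeomorphisms $f_1,f_2$ with the following properties:
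\begin{enumerate}
\item Every $f_1^mf_2^n$ is isotopic to a diffeomorphism of the standard smooth structure.
\item Let $m,n\neq0$. For any smooth structure on $Y$, diffeomorphisms homotopic to $f_1^m$ and $f_2^n$ never commute, even up to smooth isotopy.
\end{enumerate}
\end{Theorem}

The closest earlier result to Theorem~\ref{thm:main} is due to Baraglia \cite{B23}. He matched the walls missing from $\cT$ with Seiberg--Witten walls, and split $\pi_2(\cT)$ off $\pi_1\Diff(K)$. This is essentially the case of degree $2$ and trivial $G$; see also Smirnov \cite{Sm}. Giansiracusa, Kupers and Tshishiku \cite{GKT} used $\iota$ to find nonzero characteristic classes, and showed that the whole group $\pi_0\Diff(K)$ does not lift. Finite subgroups which do not lift were found in \cite{BK23,FL}; see \cite{LS} for a version for families. Nakamura's constraint was extended in \cite{B19,B21,KKN}. The obstructions over tori obtained there are torsion classes attached to an invariant $\Spinc$-structure, and they disappear on a finite cover.

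Our constraint uses infinite orbits of $\Spinc$-structures instead. It is proved in Section~\ref{sec:constraint} and applied to abelian groups in Section~\ref{sec:abelian}. In Section~\ref{sec:main} we multiply the cochains which witness it, and obtain an equivariant retraction onto the chain complex of $\cT$.

\section{Constraints on families}\label{sec:constraint}

In \cite{N}, the ends of a one-dimensional moduli space are counted for one $\Spinc$-structure preserved by the monodromy. Here we count them for infinitely many $\Spinc$-structures at once. Summation over an orbit goes back to Ruberman \cite{Ru}, and counting cell by cell to Konno \cite{Ko}. Related invariants of mapping classes appear in \cite{B26}.

Let $X$ be a closed oriented simply connected $4$-manifold with signature $\sigma$ and $b_+=d\geq2$. In this section $L=H^2(X;\Z)$. We identify $\Spinc$-structures with characteristic elements of $L$, and put
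$$
\cC=\{c\in L\mid c\text{ is characteristic and }c^2=\sigma+8\}.
$$
For $c\in\cC$, the Dirac operator has complex index $1$, and the Seiberg--Witten moduli space has virtual dimension $1-d$.

Let $\cD$ be the contractible space of maximal positive definite subspaces $Q\subset L\otimes\R$. Write $c^Q$ for the orthogonal projection of $c$ to $Q$, and call $\cD_c=\{Q\mid c^Q=0\}$ the \emph{wall} of $c$. The quadratic form $2(x^Q)^2-x^2$ is positive definite. Hence, for every compact $\Omega\subset\cD$ and every $r$,
\begin{equation}\label{eq:finite}
\{c\in\cC\mid |c^Q|\leq r\text{ for some }Q\in\Omega\}\quad\text{is finite.}
\end{equation}

Orient the tautological bundle over $\cD$, and let $G\subset\Aut(L)$ be a group preserving this orientation. Let $B$ be a simplicial complex, $\tilde B\to B$ a principal $G$-bundle, and $p\colon\tilde B\to\cD$ an equivariant map. Suppose that $p$ misses all walls over a subcomplex $B_0$. Consider the covering
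$$
\hat B=(\tilde B\times\cC)/G\to B.
$$
A cochain of $B$ with local coefficients in the permutation module $\Z[\cC]$ is the same as an integral cochain of $\hat B$ which is nonzero on only finitely many lifts of each simplex of $B$.

The tautological bundle induces an oriented bundle $H^+\to\hat B$ of rank $d$, with the section $s(b,c)=c^{p(b)}$. Over the $(d-1)$-skeleton, choose a section $\eta$ which vanishes over $B_0$, is bounded on the preimage of each simplex of $B$, and makes $s+\eta$ nowhere zero. This is possible by general position. Assign to each $d$-simplex of $\hat B$ the degree of $s+\eta$ on its boundary. By \eqref{eq:finite}, this is a cocycle of the kind just described. Its class
$$
\kappa(B,B_0)\in H^d(B,B_0;\Z[\cC])
$$
is natural. Applying the construction to $B\times[0,1]$ shows that it does not depend on $\eta$, and is unchanged by equivariant homotopies of $p$ which miss the walls over $B_0$. In particular, $\kappa(B)=\kappa(B,\emptyset)$ depends only on $\tilde B$.

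Now let $X$ be smooth. A \emph{smooth family} is a bundle $\X\to B$ with structure group $\Diff(X)$. If its monodromy lies in $G$, it determines $\tilde B$. A fiberwise metric $\{g_b\}$ then determines the period map $p(b)=H^+_{g_b}$.

\begin{Proposition}\label{prop:vanish}
Let $\X\to B$ be a smooth family with monodromy in $G$ and with a fiberwise metric. Suppose that, for $b\in B_0$ and $c\in\cC$, the unperturbed Seiberg--Witten equations for $(g_b,c)$ have no solution. Then $\kappa(B,B_0)=0$. In particular, $\kappa(B)=0$ for every smooth family.
\end{Proposition}

\begin{proof}
Consider the equations for $c\in\cC$ with a metric $g$ and a self-dual perturbation $\mu$. We normalize $\mu$ so that a reducible solution exists exactly when
$$
w(g,\mu):=c^Q+h(\mu)=0,
$$
where $Q=H^+_g$ and $h(\mu)$ is the harmonic part of $\mu$. We use three standard facts \cite{Mo,LL,BK22}.
\begin{enumerate}
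\item[(a)] If $g$ ranges over a compact set and $\sup|\mu|\leq1$, the existence of a solution bounds $|c^Q|$ by a constant independent of $c$. The moduli space over a compact set of parameters is compact, and absence of solutions is an open condition.
\item[(b)] Take a family of parameters over a $k$-simplex, with no solutions over the boundary. If $k\leq d-2$, an arbitrarily small change of $\mu$ in the interior removes all solutions. If $k=d-1$, such a change removes the reducibles and leaves finitely many regular solutions. Their signs are determined by orientations of the simplex and of $H^+$.
\item[(c)] For a generic family of parameters on $X$ over $S^{d-1}$, the signed number of solutions equals the degree of $w$, with a suitable sign convention. This is the wall-crossing formula for Dirac index $1$, comparing the given family with a constant one.
\end{enumerate}

By (a) and \eqref{eq:finite}, only finitely many lifts of a given simplex of $B$ can carry a solution with $\sup|\mu|\leq1$. So the hypothesis on $B_0$ survives a small perturbation, and we may assume that the family and its metric are smooth over each simplex.

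Each point of $\hat B$ specifies a fiber and an isomorphism class of $\Spinc$-structures on it. Over one simplex these form a family of $\Spinc$-structures, and the oriented moduli space does not depend on the choice of that family. Put $\mu=0$ over $B_0$. By induction on skeleta and (b), extend $\mu$ over the $(d-1)$-skeleton of $\hat B$, with $\sup|\mu|<1$, so that there are no solutions over the $(d-2)$-skeleton and only regular irreducible solutions over the $(d-1)$-simplices.

Let $n(e)$ be the signed number of solutions over a $(d-1)$-simplex $e$ of $\hat B$. By the finiteness above, $n\in C^{d-1}(B,B_0;\Z[\cC])$. The section $\eta=h(\mu)$ is one of the sections allowed in the definition of $\kappa$, and $s+\eta=w$. Over a $d$-simplex $e'$ of $\hat B$ the family is trivial, so (c) says that $n(\partial e')$ is the degree of $w$ on $\partial e'$. Thus the cocycle representing $\kappa(B,B_0)$ is the coboundary of $n$.
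\end{proof}

\section{Nonsmoothable free abelian groups}\label{sec:abelian}

We keep the notation of Section~\ref{sec:constraint}. The class $\kappa$ is detected by a compact flat which crosses a wall. Intersections of this kind are a classical source of cohomology of arithmetic groups \cite{MR}, and Tshishiku \cite{T} used them to produce characteristic classes of manifold bundles.

\begin{Proposition}\label{prop:flat}
Let $c\in\cC$, and let $P_1,\dots,P_d\subset L\otimes\Q$ be mutually orthogonal planes of signature $(1,1)$ with no nonzero rational isotropic vectors. Suppose that the projection of $c$ to each $P_i$ has negative square. Then there are $a_1,\dots,a_d\in\Aut(L)$, with $a_i$ the identity on $P_i^\perp$, which generate a group $A\cong\Z^d$ with the following property. For no subgroup $A'\subset A$ of finite index, and no smooth structure on $X$, is the inclusion $A'\to\Aut(L)$ the monodromy of a smooth family over $BA'$.
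\end{Proposition}

\begin{proof}
Pell's equation gives an isometry of the lattice $P_i\cap L$ with positive eigenvalues $e^{\pm\theta_i}\neq1$. After taking a power, it acts trivially on the discriminant group. It then extends by the identity on $P_i^\perp$ to an isometry $a_i$ of $L$. These isometries commute and generate $A\cong\Z^d$.

Choose an orthogonal basis $y_i,z_i$ of $P_i\otimes\R$ with $y_i^2=1$ and $z_i^2=-1$, such that the vectors
$$
\ell_i(t)=\cosh(\theta_it)\,y_i+\sinh(\theta_it)\,z_i
$$
satisfy $a_i\ell_i(t)=\ell_i(t+1)$. Then
$$
p(t_1,\dots,t_d)=\spn\{\ell_1(t_1),\dots,\ell_d(t_d)\}
$$
is an $A$-equivariant map $\R^d\to\cD$, and $A$ preserves the orientation of the tautological bundle. Take $B=\R^d/A'$.

The stabilizer of $c$ in $A$ is trivial, because $c$ has nonzero projection to each $P_i$. So the component of $\hat B$ belonging to the orbit $A'c$ is $\R^d$, and the corresponding summand of $H^d(B;\Z[\cC])$ is $H^d_{\mathrm{cpt}}(\R^d;\Z)=\Z$. On this component the section $s$ has coordinates $c\cdot\ell_i(t_i)$. If the projection of $c$ to $P_i$ is $\alpha y_i+\beta z_i$, then $|\beta|>|\alpha|$, and
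$$
c\cdot\ell_i(t)=\alpha\cosh(\theta_it)-\beta\sinh(\theta_it)
$$
has exactly one zero, which is simple. Hence this component of $\kappa(B)$ is $\pm1$, and Proposition~\ref{prop:vanish} applies.
\end{proof}

The hypothesis can be met whenever the signature is sufficiently negative.

\begin{Theorem}\label{thm:general}
If $b_+=d\geq2$ and $\sigma<-8$, then $\Aut(L)$ contains a subgroup $A\cong\Z^d$ with the property in Proposition~\ref{prop:flat}.
\end{Theorem}

\begin{proof}
If $L$ is odd, take $c=(3,1,\dots,1;1,\dots,1)$ in a diagonal basis. If $L$ is even, take $c=2v$ with $v$ in a hyperbolic summand and $v^2=(\sigma+8)/4$. In both cases $c\in\cC$ and $c^2<0$.

Choose mutually orthogonal positive vectors $u_1,\dots,u_d\in c^\perp$. Their orthogonal complement $W\subset L\otimes\Q$ is negative definite, contains $c$, and has dimension at least $d+9$. We choose $v_1,\dots,v_d\in W$ inductively. Let $W_i\subset W$ be the orthogonal complement of $v_1,\dots,v_{i-1}$, and assume that the projection $c_i$ of $c$ to $W_i$ is nonzero. By Meyer's theorem, the quadric $\{v^2=-2u_i^2\}$ in $W_i$ has a rational point, so its rational points are Zariski dense. Pick one, $v_i$, which is neither orthogonal nor parallel to $c_i$. Then $c_{i+1}\neq0$. The planes $P_i=\spn\{u_i,v_i\}$ satisfy the hypothesis of Proposition~\ref{prop:flat}.
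\end{proof}

By Wall's theorem \cite{W}, every isometry of the intersection form of $2\CP\#n\CPb$, $n\geq2$, is induced by a diffeomorphism. Baraglia \cite{B26} showed that for $n\geq11$ the surjection $\pi_0\Diff\to\Aut(L)$ has no section. Two commuting mapping classes define a smooth family over $T^2$. So Theorem~\ref{thm:general} shows that there is no section over any subgroup of finite index either.

\begin{proof}[Proof of Theorem~\ref{thm:Z2}]
Write $Y=Y_1\#Y_2$ with $Y_1=\CP\#10\CPb$ and $Y_2=\CP\#2\CPb$. In the standard bases, put
\begin{align*}
c_1&=(3;1,\dots,1),&u_1&=(10;3,\dots,3)&&\text{in }H^2(Y_1;\Z),\\
c_2&=(1;1,1),&u_2&=(2;1,1)&&\text{in }H^2(Y_2;\Z).
\end{align*}
Then $c=c_1+c_2$ is characteristic and $c^2=-2=\sigma+8$. On $P_i=\spn\{u_i,c_i\}$ the intersection form is $10x^2-y^2$ for $i=1$ and $2x^2-y^2$ for $i=2$. Proposition~\ref{prop:flat} gives isometries $a_1,a_2$, with $a_i$ acting only on $H^2(Y_i;\Z)$.

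Realize $a_i$ by a homeomorphism of $Y_i$, and isotope it to be the identity on a ball \cite{FQ}. Extending by the identity, we get commuting homeomorphisms $f_1,f_2$ of $Y$. Homeomorphisms of $Y$ with the same action on cohomology are isotopic \cite{Q,GGHKP}, so Wall's theorem gives (1). If (2) failed, there would be a smooth family over $T^2$ with monodromy $a_1^m,a_2^n$. This contradicts Proposition~\ref{prop:flat}.
\end{proof}

From now on, $L$ is the K3 lattice. Thus $d=3$, $\sigma=-16$, and $\cC$ consists of the doubles of the roots. We identify $\cC$ with the set of roots and write $\cD_\delta$ for the walls. Then $\cT=\cD\setminus\bigcup_\delta\cD_\delta$. Let $\Ein\subset\Met$ be the subspace of Ricci-flat metrics of unit volume in the space of all metrics on $K$. We use the global Torelli theorem in the following form; see \cite[Chapter 12]{Be} and \cite{Lo,GKT,B23}.

\begin{Theorem}\label{thm:Torelli}
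The group $\Gamma$ consists of the isometries of $L$ which preserve the orientation of positive $3$-planes. The period map $\Ein\to\cT$ is a principal bundle for the kernel $\Diff_1(K)$ of $\Diff(K)\to\Gamma$.
\end{Theorem}

Consequently, $\cM_G$ is weakly equivalent to the homotopy quotient of $\Ein$ by $\Diff_G(K)$, and $\iota$ is induced by the inclusion $\Ein\subset\Met$.

\begin{proof}[Proof of Theorem~\ref{thm:Z3}]
The walls form a locally finite family of submanifolds of codimension $3$, so $\cT$ is simply connected. Hence $\pi_1\cM_\Gamma=\Gamma$, and $\iota$ gives a section $\Gamma\to\pi_0\Diff(K)$, as observed in \cite{BK23}.

Write $L=3H\oplus2E_8$, with $H$ the hyperbolic plane and $E_8$ negative definite. Take a vector $u_i$ of square $4$ in the $i$-th copy of $H$. In one copy of $E_8$, let $\delta$ be the root at the trivalent vertex of the Dynkin diagram, and let $v_1,v_2,v_3$ be its neighbors. The planes $P_i=\spn\{u_i,v_i\}$ are mutually orthogonal and carry the form $4x^2-2y^2$. The projection of $2\delta$ to $P_i$ is $\pm v_i$. So Proposition~\ref{prop:flat} applies; one may take
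$$
a_i(u_i)=17u_i+24v_i,\qquad a_i(v_i)=12u_i+17v_i.
$$
Let $A$ be the image of $\langle a_1,a_2,a_3\rangle$ under the section. Then (2) is Proposition~\ref{prop:flat}, since a lift of $A'$ would give a flat family over $BA'$. If $A''\subset A$ has rank at most $2$, the bundle $\cM_{A''}\to BA''$ has a section because its fiber $\cT$ is simply connected. This proves (1).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We first describe the homology of $\cT$ in a way which is invariant under $\Gamma(3)$. Choose one element from each pair $\pm r$ of nonzero elements of $L/3L$, and list the chosen elements as $r_1,\dots,r_m$. Let $\Delta_j$ be the set of roots congruent to $r_j$, and call these the roots of \emph{color} $j$. Each $\Delta_j$ is $\Gamma(3)$-invariant. The union $\Delta^+=\bigcup_j\Delta_j$ contains exactly one root from each pair $\pm\delta$.

Distinct roots $\delta,\delta'\in\Delta^+$ in a negative definite subspace have different colors. Indeed, $(\delta-\delta')^2\geq-8$, whereas $\delta-\delta'=3v\neq0$ would give $(\delta-\delta')^2\leq-18$.

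Call a finite set $S\subset\Delta^+$ \emph{admissible} if it spans a negative definite subspace and, for every nonempty $S'\subset S$, the root of least color in $\Delta^+\cap\spn S'$ belongs to $S'$. The empty set is admissible. This is the ``no broken circuit'' condition from the theory of arrangements \cite{OT}. We need three of its immediate properties:
\begin{itemize}
\item admissibility is preserved by $\Gamma(3)$;
\item subsets of admissible sets are admissible;
\item an admissible set contains at most one root of each color.
\end{itemize}

Let $x_\delta\in H^2(\cD\setminus\cD_\delta;\Z)$ be the class whose coboundary is the Thom class of the wall $\cD_\delta$, and put $x_S=\prod_{\delta\in S}x_\delta$. The next lemma is an analogue of the Orlik--Solomon theorem. For linear arrangements of codimension $3$, compare \cite{Mos}.

\begin{Lemma}\label{lem:nbc}
The map $z\mapsto(\langle x_S,z\rangle)_S$ is an isomorphism
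$$
H_*(\cT;\Z)\to\bigoplus_{S\ \mathrm{admissible}}\Z.
$$
\end{Lemma}

\begin{proof}
The space $\cD$ is a symmetric space of noncompact type. For a set $F$ of roots, $\cD_F=\bigcap_{\delta\in F}\cD_\delta$ is nonempty exactly when $\spn F$ is negative definite. It is then a totally geodesic submanifold of codimension $3\dim\spn F$. So it meets every open metric ball $U$ in a convex set.

Let $V=U\cap\cD_F$ be nonempty. Let $V_1,\dots,V_k$ be distinct, nonempty, proper subsets of $V$ of the form $V\cap\cD_\delta$, with corresponding classes $x_1,\dots,x_k$. Any two of them are transverse in $V$. For $I\subset\{1,\dots,k\}$, put $V_I=\bigcap_{i\in I}V_i$, with $V_\emptyset=V$. Call $I$ \emph{good} if $V_I\neq\emptyset$ and, for each nonempty $I'\subset I$, the least $i$ with $V_i\supset V_{I'}$ belongs to $I'$.

We claim that the products $x_I=\prod_{i\in I}x_i$, for good $I$, form a basis of $H^*(V\setminus\bigcup_iV_i;\Z)$. We use induction on $k$, for all $V$ at once; the case $k=0$ is clear. Put
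$$
O'=V\setminus\bigcup_{i<k}V_i,\qquad O=O'\setminus V_k,\qquad O''=O'\cap V_k.
$$
The space $O''$ is the complement in $V_k$ of the nonempty sets $V_i\cap V_k$ with $i<k$. When several of these coincide, retain the least index. By induction, $O'$ and $O''$ have cohomology only in even degrees. So the Gysin sequence breaks into short exact sequences
$$
0\to H^q(O')\to H^q(O)\to H^{q-2}(O'')\to0.
$$
The last map sends $x_ky$ to $\pm y|_{O''}$ for $y\in H^*(O')$. The good sets not containing $k$ are the good sets for $O'$. Since $k$ is the largest index, the good sets containing $k$ are the sets $I\cup\{k\}$ with $I$ good for $O''$. By transversality, the classes $x_i$ restrict on $O''$ to the corresponding classes of that arrangement. This proves the claim.

Now take $V=U$ and all the walls which meet $U$. There are finitely many by \eqref{eq:finite}. Order them by color, breaking ties arbitrarily. The good sets are then the admissible sets $S$ with $\cD_S\cap U\neq\emptyset$. If $S$ is admissible and $\cD_S\cap U=\emptyset$, then $x_S$ vanishes on $U\cap\cT$: the claim, applied to the walls of $S$ alone, shows that their complement in $U$ has no cohomology in degree $2|S|$. Thus the map in the lemma identifies $H_*(U\cap\cT)$ with the sum over those admissible $S$ for which $\cD_S$ meets $U$. Taking the direct limit over an exhaustion of $\cD$ by balls proves the lemma.
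\end{proof}

We now bring in gauge theory. Let $(B,B_0)$ be a simplicial pair weakly equivalent to the homotopy quotient of $(\Met,\Ein)$ by $\Diff_{\Gamma(3)}(K)$. It carries a smooth family with a fiberwise metric which is Ricci-flat over $B_0$. To prove part (2) at the same time, we allow $B$ to have further components, carrying any smooth family with monodromy in $\Gamma(3)$ and fiber homeomorphic to $K$.

Let $(Z,Z_0)$ be the principal $\Gamma(3)$-bundle over $(B,B_0)$. By Theorem~\ref{thm:Torelli}, the period map $p\colon Z_0\to\cT$ is a weak equivalence. Write $C_*$ for integral simplicial chains.

\begin{Proposition}\label{prop:retract}
There are a nonnegatively graded complex $N$ of $\Gamma(3)$-modules and equivariant chain maps
$$
C_*(Z)\xrightarrow{\ \Phi\ }N\xrightarrow{\ \varepsilon\ }\Z
$$
such that $\varepsilon\Phi$ is the augmentation, and the restriction of $\Phi$ to $C_*(Z_0)$ is a quasi-isomorphism.
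\end{Proposition}

\begin{proof}
Using a mapping cylinder, embed $B$ in a simplicial model $B'$ of $B\Gamma(3)$ so that $Z$ is the preimage of $B$ in the contractible universal cover $Z'$. Extend $p$ equivariantly over $Z'$, and put $P=C_*(Z')$. Choose a cocycle representing $\kappa(B',B_0)$. It is an equivariant homomorphism $\kappa\colon P_3\to\Z[\cC]$ which vanishes on $\partial P_4$ and on $C_3(Z_0)$.

For a Ricci-flat metric, the Weitzenb\"ock formula shows that every solution of the unperturbed equations is reducible. There are no reducibles for $c=2\delta$, because the period point lies in $\cT$. So Proposition~\ref{prop:vanish} applies to $(B,B_0)$, one component at a time. It gives an equivariant homomorphism $n\colon C_2(Z)\to\Z[\cC]$ with
\begin{equation}\label{eq:n}
n\partial=\kappa\ \text{ on }C_3(Z),\qquad n=0\ \text{ on }C_2(Z_0).
\end{equation}
Extend $\kappa$ and $n$ by zero in the other degrees. Let $\kappa_j$ and $n_j$ be their components in $M_j=\Z[\Delta_j]$.

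\emph{Step 1: one color.} Let $E_j=P\oplus M_j$, with $M_j$ placed in degree $2$, and with differential
$$
D(a,y)=(\partial a,\kappa_j(a)).
$$
This is a complex of $\Gamma(3)$-modules because $\kappa_j\partial=0$. By \eqref{eq:n},
$$
\varphi_j\colon C_*(Z)\to E_j,\qquad\varphi_j(a)=(a,n_j(a)),
$$
is an equivariant chain map.

\emph{Step 2: all colors.} Let $T=E_1\otimes\dots\otimes E_m$, with the diagonal action. As a graded group, $T=\bigoplus_ST_S$, where $S$ runs over the subsets of $\Delta^+$ with at most one root of each color. The $j$-th factor of $T_S$ is $\Z\delta$ if $S$ contains a root $\delta$ of color $j$, and is $P$ otherwise. The differential maps $T_S$ into the sum of the $T_{S'}$ with $S'\supset S$. A set containing an inadmissible set is inadmissible. Therefore
$$
J=\bigoplus_{S\ \mathrm{inadmissible}}T_S
$$
is an invariant subcomplex. Put $N=T/J$.

An ordering of the vertices of $B$ gives an equivariant iterated Alexander--Whitney map $C_*(Z)\to C_*(Z)^{\otimes m}$. Let $\Phi$ be its composite with $\varphi_1\otimes\dots\otimes\varphi_m$ and the projection to $N$. Let $\varepsilon$ be the projection to $T_\emptyset=P^{\otimes m}$ followed by the augmentation. Then $\varepsilon\Phi$ is the augmentation of $C_*(Z)$.

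\emph{Step 3: the restriction to $Z_0$.} Whether a map is a quasi-isomorphism does not depend on the group action, so we now forget the action. Since $Z'$ is contractible, there are homomorphisms $b_j\colon P_2\to M_j$ with $b_j\partial=\kappa_j$. Extend them by zero in the other degrees. The map
$$
(a,y)\mapsto(a,y-b_j(a))
$$
is an isomorphism from $E_j$ to the direct sum of the complexes $P$ and $M_j$. The tensor product of these isomorphisms, and its inverse, map $T_S$ into the sum of the $T_{S'}$ with $S'\supset S$. So they preserve $J$, and we obtain
$$
H_*(N)\cong\bigoplus_{S\ \mathrm{admissible}}\Z,
$$
with the summand of $S$ in degree $2|S|$.

For $\delta\in\Delta_j$, let $b_\delta$ and $\kappa_\delta$ be the $\delta$-components of $b_j$ and $\kappa_j$. By construction, $\kappa_\delta$ represents the pullback of the Thom class under
$$
p\colon(Z',Z_0)\to(\cD,\cD\setminus\cD_\delta).
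$$
The restriction $b_\delta|_{Z_0}$ is a cocycle, and the coboundary isomorphism $H^2(Z_0)\to H^3(Z',Z_0)$ takes its class to $[\kappa_\delta]$. Hence it represents $p^*x_\delta$.

On $C_*(Z_0)$ we have $n=0$, so in the new coordinates $\varphi_j(a)=(a,-b_j(a))$. The Alexander--Whitney map computes cup products. Therefore the $S$-component of $\Phi_*(z)$, for $z\in H_*(Z_0)$, is
$$
(-1)^{|S|}\langle p^*x_S,z\rangle.
$$
By Lemma~\ref{lem:nbc}, $\Phi_*\colon H_*(Z_0)\to H_*(N)$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $G\subset\Gamma(3)$. For a nonnegatively graded complex $C$ of $G$-modules, put
$$
\mathcal H(C)=H_*\bigl(C\otimes^{\mathbf L}_{\Z G}R\bigr).
$$
This functor takes quasi-isomorphisms to isomorphisms. We have $\mathcal H(\Z)=H_*(G;R)$, $\mathcal H(C_*(Z_0))=H_*(\cM_G;R)$ and $\mathcal H(C_*(Z))=H_*(Z/G;R)$. If $i\colon C_*(Z_0)\to C_*(Z)$ is the inclusion, Proposition~\ref{prop:retract} allows us to define
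$$
\rho=\mathcal H(\Phi i)^{-1}\circ\mathcal H(\Phi)\colon H_*(Z/G;R)\to H_*(\cM_G;R).
$$
It is a left inverse of $\mathcal H(i)$. Because $\varepsilon\Phi$ is the augmentation, $\rho$ commutes with the maps to $H_*(G;R)$.

If $B$ has no further components, then $Z/G\simeq B\Diff_G(K)$, and we get (1). For (2), add a simplicial model of the base of the given family to $B$. As its monodromy lies in $G$, this base maps to $Z/G$ over $BG$. A homology class of the base and its image under $\rho$ then have the same image in $H_*(G;R)$.

Now let $G$ be arbitrary and $R$ a $\Q$-vector space. The subgroup $G'=G\cap\Gamma(3)$ is normal and of finite index in $G$. The two groups in (1) are the $G/G'$-coinvariants of the corresponding groups for $G'$. Taking coinvariants of a finite group is exact over $\Q$, so $\iota_*$ is injective, and hence split. For (2), pull the family back to the finite cover of its base determined by $G'$. This cover surjects on homology with coefficients in $R$, and the case already proved applies to it.
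\end{proof}

\section{Remarks}

We record two consequences, and then two questions which remain open here.

First, let $\Diff_0(K)$ be the identity component. Since $\cT$ is simply connected, $\iota\colon\cT\to B\Diff_1(K)$ lifts to $B\Diff_0(K)$. So Theorem~\ref{thm:main} and Lemma~\ref{lem:nbc} give the following: \emph{for each $k=1,\dots,19$, the group $H_{2k}(B\Diff_0(K);\Z)$ has a free abelian direct summand of infinite rank.} Indeed, $2E_8$ together with one root from each copy of $H$ spans a negative definite subspace of dimension $19$. Its root-spanned subspaces and their $\Gamma$-translates give infinitely many negative definite root-spanned subspaces of each dimension $k$, and each of these has an admissible basis. The case $k=1$ is in \cite{B23}.

Second, in low dimensions the comparison holds for the monodromy itself: \emph{if $B$ is a complex of dimension at most $3$, a homomorphism $\pi_1B\to\Gamma(3)$ is the monodromy of a smooth family of K3 surfaces if and only if it is the monodromy of a Ricci-flat family.} To see this, note that $\pi_2(\cT)=H_2(\cT)=\Z[\Delta^+]$ by Lemma~\ref{lem:nbc}. The only obstruction to deforming the period map equivariantly into $\cT$ lies in $H^3(B;\Z[\Delta^+])$. Its coordinates on a $3$-simplex are the degrees which define $\kappa(B)$. So it vanishes for a smooth family, by Proposition~\ref{prop:vanish}.

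We do not know whether $\iota$ has a homotopy left inverse. Our retraction exists only for chain complexes, and it gives no information on the homotopy groups of $\Diff(K)$ beyond $\pi_1$.

Finally, Nakamura's problem on his own manifold is not settled here. Nor do we know a pair of diffeomorphisms of a closed simply connected $4$-manifold which commute up to \emph{smooth} isotopy but have no commuting representatives. Such a pair already defines a smooth family over $T^2$. Thus rank $3$, as in Theorem~\ref{thm:Z3}, is the lowest rank in which a constraint on families can obstruct the lifting of a free abelian subgroup of $\pi_0\Diff$.

\begin{thebibliography}{99}

\bibitem{B19} D.~Baraglia, \emph{Obstructions to smooth group actions on 4-manifolds from families Seiberg--Witten theory}, Adv. Math. \textbf{354} (2019), 106730.

\bibitem{B21} D.~Baraglia, \emph{Constraints on families of smooth 4-manifolds from Bauer--Furuta invariants}, Algebr. Geom. Topol. \textbf{21} (2021), 317--349.

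\bibitem{B23} D.~Baraglia, \emph{Non-trivial smooth families of K3 surfaces}, Math. Ann. \textbf{387} (2023), 1719--1744.

\bibitem{B26} D.~Baraglia, \emph{On the mapping class groups of simply connected smooth 4-manifolds}, Algebr. Geom. Topol. \textbf{26} (2026), 1635--1653.

\bibitem{BK22} D.~Baraglia and H.~Konno, \emph{On the Bauer--Furuta and Seiberg--Witten invariants of families of 4-manifolds}, J. Topol. \textbf{15} (2022), 505--586.

\bibitem{BK23} D.~Baraglia and H.~Konno, \emph{A note on the Nielsen realization problem for K3 surfaces}, Proc. Amer. Math. Soc. \textbf{151} (2023), 4079--4087.

\bibitem{Be} A.~L.~Besse, Einstein manifolds, Springer, 1987.

\bibitem{FL} B.~Farb and E.~Looijenga, \emph{The Nielsen realization problem for K3 surfaces}, J. Differential Geom. \textbf{127} (2024), 505--549.

\bibitem{FQ} M.~H.~Freedman and F.~Quinn, Topology of 4-manifolds, Princeton University Press, 1990.

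\bibitem{GGHKP} D.~Gabai, D.~Gay, D.~Hartman, V.~Krushkal and M.~Powell, \emph{Pseudo-isotopies of simply connected 4-manifolds}, arXiv:2311.11196.

\bibitem{GKT} J.~Giansiracusa, A.~Kupers and B.~Tshishiku, \emph{Characteristic classes of bundles of K3 manifolds and the Nielsen realization problem}, Tunis. J. Math. \textbf{3} (2021), 75--92.

\bibitem{KKN} T.~Kato, H.~Konno and N.~Nakamura, \emph{Rigidity of the mod 2 families Seiberg--Witten invariants and topology of families of spin 4-manifolds}, Compos. Math. \textbf{157} (2021), 770--808.

\bibitem{Ko} H.~Konno, \emph{Characteristic classes via 4-dimensional gauge theory}, Geom. Topol. \textbf{25} (2021), 711--773.

\bibitem{LL} T.-J.~Li and A.-K.~Liu, \emph{Family Seiberg--Witten invariants and wall crossing formulas}, Comm. Anal. Geom. \textbf{9} (2001), 777--823.

\bibitem{LS} Y.~Lin and Y.~Sha, \emph{On the homotopy coherent Nielsen realization problem for K3-type 4-manifolds}, arXiv:2606.24482.

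\bibitem{Lo} E.~Looijenga, \emph{Teichm\"uller spaces and Torelli theorems for hyperk\"ahler manifolds}, Math. Z. \textbf{298} (2021), 261--279.

\bibitem{MR} J.~J.~Millson and M.~S.~Raghunathan, \emph{Geometric construction of cohomology for arithmetic groups I}, Proc. Indian Acad. Sci. Math. Sci. \textbf{90} (1981), 103--123.

\bibitem{Mo} J.~W.~Morgan, The Seiberg--Witten equations and applications to the topology of smooth four-manifolds, Princeton University Press, 1996.

\bibitem{Mos} D.~Moseley, \emph{Equivariant cohomology and the Varchenko--Gelfand filtration}, J. Algebra \textbf{472} (2017), 95--114.

\bibitem{N} N.~Nakamura, \emph{Smoothability of $\Z\times\Z$-actions on 4-manifolds}, Proc. Amer. Math. Soc. \textbf{138} (2010), 2973--2978.

\bibitem{OT} P.~Orlik and H.~Terao, Arrangements of hyperplanes, Springer, 1992.

\bibitem{Q} F.~Quinn, \emph{Isotopy of 4-manifolds}, J. Differential Geom. \textbf{24} (1986), 343--372.

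\bibitem{Ru} D.~Ruberman, \emph{Positive scalar curvature, diffeomorphisms and the Seiberg--Witten invariants}, Geom. Topol. \textbf{5} (2001), 895--924.

\bibitem{Sm} G.~Smirnov, \emph{Symplectic mapping class groups of K3 surfaces and Seiberg--Witten invariants}, Geom. Funct. Anal. \textbf{32} (2022), 280--301.

\bibitem{T} B.~Tshishiku, \emph{Geometric cycles and characteristic classes of manifold bundles}, Comment. Math. Helv. \textbf{96} (2021), 1--45.

\bibitem{W} C.~T.~C.~Wall, \emph{Diffeomorphisms of 4-manifolds}, J. London Math. Soc. \textbf{39} (1964), 131--140.

\end{thebibliography}
\end{document}
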